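# SRPT in the steady-state M/G/k queue: a constant-factor bound at every load

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the M/G/k queue under the shortest remaining processing time (SRPT) policy. We prove that its mean response time is within an absolute constant factor of the optimum, for every number of servers, every load $\rho<1$ and every job size distribution with finite mean. The best previous guarantee was a factor of order $\min\{k,1+\log\frac1{1-\rho}\}$. More precisely, the mean number of waiting jobs is $O(\sqrt{k\rho\,n_*}+n_*)$, where $n_*$ is the mean number of jobs under SRPT on one server of speed $k$. This order is attained by Pareto job sizes.

The proof inserts an artificial job, which can advance only on capacity that smaller jobs leave unused. We estimate its progress conditionally on the rare event that many servers are idle.

## 1. Introduction

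On a single server, SRPT minimizes the number of jobs present at all times (Schrage [12]), and its mean response time under Poisson arrivals is known explicitly (Schrage and Miller [13]). With $k\ge2$ servers, SRPT may finish small jobs early and then hold too few jobs to keep the servers busy. Leonardi and Raz [11] showed that on adversarial inputs this costs a factor logarithmic in the ratio of the largest to the smallest job size. They also showed that every online policy loses a factor of that order.

For Poisson input, the first analysis is due to Grosof, Scully and Harchol-Balter [6]. They proved that SRPT is asymptotically optimal as $\rho\uparrow1$, with $k$ and the size distribution fixed, under a condition close to finite variance. Their benchmark is the *pooled* system, which runs SRPT on one server of speed $k$. Grosof [4] posed the analysis of SRPT away from this limit as an open problem. The work of Scully, Grosof and Harchol-Balter [15], sharpened by Scully [14] (see also [9]), shows that the mean number of jobs exceeds that of the pooled system by at most
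$$3.775\,(k-1)\log\frac1{1-\rho}.$$
The optimal mean number of jobs is at least $k\rho$, and at least $\log\frac1{1-\rho}$ [17]. SRPT is therefore within a factor $O(\min\{k,1+\log\frac1{1-\rho}\})$ of optimal.

More recently, Wang and Grosof [16] improved the lower bounds at moderate load, and Grosof and Hurtado-Lange [5] showed that SRPT is never exactly optimal for $k\geq 2$. Dong and Ibrahim [2] treated overloaded many-server systems with abandonment. These results leave open whether the logarithmic loss of the adversarial model can occur in the M/G/k queue, when $k$, $\rho$ and the size distribution vary together.

We show that it cannot: the ratio of SRPT to the optimum is bounded by an absolute constant. This follows from a bound on the mean number of waiting jobs, which we show is sharp. We also improve the additive bound above to $O(k+\sqrt k\log\frac1{1-\rho})$.

The loss from having $k$ servers is governed by how many servers are free of small jobs, at the times when at least one is. Earlier bounds replace this number by $k$ at every scale of job size. We show that it is much smaller, in three steps.

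1. Given the jobs already completed, the jobs in the system form a Poisson process. As a result, servers become idle in groups.
2. An artificial job can use only one server of such a group, so it advances slowly.
3. Many large jobs are therefore present even in atypically empty states, and this makes large groups of idle servers unlikely.

Several tools have precedents. Lemma 1 is the SRPT counterpart of the FCFS comparison that Gamarnik and Goldberg [3, Lemma 2] use to add artificial arrivals to a multiserver queue. Related SRPT couplings appear in [1, 5]. Tracking a job through the capacity left by smaller jobs is the tagged-job method of [6]. Proposition 1(b) is a form of the work decomposition and work integral identity of [14, 15]; see also [1]. For constant job sizes, Lemma 4 reduces to the distributional form of Little's law [7].

Section 2 states the results. Section 3 develops the comparison and the Poisson structure. Section 4 bounds the number of jobs in terms of idle servers, and Section 5 estimates the idle servers. Sections 6 and 7 prove the upper and lower bounds, and Section 8 lists open questions. Three technical proofs are in the Appendix.

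## 2. Main results

Jobs arrive in a Poisson process of rate $\lambda>0$. Their sizes are i.i.d. copies of a random variable $S>0$. There are $k\ge1$ servers of unit speed, a job uses at most one server at a time, and preemption is free. Put $a=\lambda E[S]$ and $\rho=a/k$, and assume $\rho<1$. SRPT serves the $k$ jobs of least remaining size, or all jobs if fewer are present. Ties are broken by order of arrival.

Start the system empty and let $N(t)$ be the number of jobs at time $t$. We use three quantities.

- $n_{\rm SRPT}=\lim_{t\to\infty}E[N(t)]$ under SRPT. The limit exists by Lemma 1 below.
- $n_*$ is the same limit for the pooled system.
- $n_{\rm OPT}$ is the infimum of $\liminf_{t\to\infty}t^{-1}\int_0^tE[N(s)]\,ds$ over all $k$-server policies, including those that know the future.

By Little's law, dividing by $\lambda$ gives the corresponding mean response times. Every job stays at least as long as its size. Also, the pooled server can imitate any $k$-server schedule, and SRPT is optimal for it [12]. Hence
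$$\max\{a,n_*\}\le n_{\rm OPT}\le n_{\rm SRPT}.\tag{1}$$
The difference $n_{\rm SRPT}-a$ is the mean number of waiting jobs.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $k$, $\lambda$ and $S$ with $\rho<1$,*
$$n_{\rm SRPT}\le a+C\big(\sqrt{a\,n_*}+n_*\big).$$
*In particular, $n_{\rm SRPT}\le(1+2C)\,n_{\rm OPT}$.*

Thus the larger of the two elementary lower bounds in (1) always has the right order, and SRPT achieves that order. Moreover, $n_{\rm SRPT}/n_{\rm OPT}\to1$ along any sequence of systems with $n_*/a\to0$.

The same argument yields two bounds whose error terms do not involve the size distribution.

**Theorem 2.** *For all $k$, $\lambda$ and $S$ with $\rho<1$, and an absolute constant $C$,*
$$n_{\rm SRPT}\le a+\frac{\rho}{2(1-\rho)}\qquad\text{and}\qquad n_{\rm SRPT}\le n_*+C\Big(k+\sqrt k\,\log\frac1{1-\rho}\Big).$$

Our last result shows that neither error term in Theorem 1 can be reduced in order.

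**Theorem 3.** *Suppose $1-\rho\le(ek)^{-3}$. Then*
$$n_{\rm SRPT}\ge k+\sqrt{\tfrac k2\log\tfrac1{1-\rho}}.$$
*If also $P(S>x)=x^{-\alpha}$ for $x\ge1$, with $1<\alpha<2$, then $n_{\rm SRPT}\ge a+c_\alpha(\sqrt{a\,n_*}+n_*)$, where $c_\alpha>0$ depends only on $\alpha$.*

Throughout, $X\lesssim Y$ means that $X\le CY$ for an absolute constant $C$.

## 3. Comparison and Poisson structure

### 3.1. Comparison and notation

**Lemma 1.** *Consider two SRPT systems with piecewise constant numbers of servers $k_1(t)\ge k_2(t)$, both initially empty. Suppose each arrival to system 1 is matched with a distinct simultaneous arrival to system 2 of at least the same size. Then, at all times and for all $i$, the $i$th largest remaining size in system 1 is at most that in system 2. Missing jobs are given size zero.*

See the Appendix for the proof.

Let $\nu=\lambda P(S\in\cdot)$, and define
$$v(x)=k-\int_{(0,x]}y\,\nu(dy),\qquad u(x)=k-\int(y\wedge x)\,\nu(dy),\qquad w(x)=\frac12\int(y\wedge x)^2\,\nu(dy).$$
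The formula of Schrage and Miller [13], in the form used in [14, 15], states that
$$n_*=\int_0^\infty\frac{w(r)}{r^2v(r)}\,dr.\tag{2}$$

**Lemma 2.** *It suffices to prove Theorems 1 and 2, and inequality (17) of Section 7, when $S$ is bounded and has a density.*

This is also proved in the Appendix. Until the end of the proof of (17), we assume that $S$ has a density and that $S\le M$.

The functions $u\le v$ are then absolutely continuous and decrease from $k$ to $k-a$. They satisfy
$$u'(x)=-\nu(x,\infty),\qquad w'(x)=-xu'(x),\qquad (u(x)/x)'=-v(x)/x^2.$$
Integration by parts gives
$$\int_y^\infty\frac{u(r)}r\,d\frac1{v(r)}=\frac{\nu(y,\infty)}{v(y)}\le\frac1y.\tag{3}$$
Set $\sigma(x)^2=\int_0^xy^2\,\nu(dy)$ and
$$V(x)=\int_0^xv(y)\,dy=xv(x)+\sigma(x)^2=xu(x)+2w(x).$$
We measure variability and scale by
$$\beta(x)=\frac{V(x)}{xv(x)}\ge1,\qquad L(x)=\max\Big\{0,\log\frac{\sqrt k}{v(x)}\Big\}.$$

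**Lemma 3.** *We have $n_*\ge\rho$, and $\beta(x)\le1+2n_*$ for all $x$. Moreover,*
$$L(\infty)\le\int\beta\,dL\le\int\beta\,d(-\log v)\le2n_*.$$

*Proof.* Note that $(u+w/r)'=-w/r^2$. Hence $\int_0^\infty w/r^2\,dr=a$, and (2) gives $n_*\ge a/k$.

Since $w$ increases and $v$ decreases, $w(x)/(xv(x))\le n_*$ by (2). This bounds $\beta=u/v+2w/(xv)$.

Finally, integration by parts in (2) gives $n_*=\int(u+w/r)\,d(1/v)$, as both boundary terms equal $1$. On the other hand, $\int\beta\,d(-\log v)=\int(u+2w/r)\,d(1/v)$. ∎

Represent the input by a Poisson process $\omega$ of pairs (arrival time, size) on $\mathbb R\times(0,\infty)$, with intensity $\mu(dt,dy)=dt\,\nu(dy)$.

Whichever subset of these jobs is fed to the $k$ servers, their workload exceeds that of the stationary pooled system by at most $kM$. They are therefore empty whenever the pooled system has emptied and a further time $kM$ has passed without arrivals. These epochs form a renewal process whose gaps have exponential moments. This defines stationary versions of all the systems below, with all moments finite. The construction is unaffected by adding finitely many jobs.

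Let $\mathcal Q^x$ be the stationary $k$-server SRPT system fed only by the jobs of size at most $x$. Write $N^x(t)$ for its number of jobs, $W^x(t)$ for its workload, and $I^x(t)=(k-N^x(t))^+$ for its number of idle servers.

If larger jobs are added to $\mathcal Q^x$, its own jobs are still served by SRPT, on a varying number of servers that is at most $k$. Lemma 1 therefore gives the following.

> **(M)** Adding jobs of size greater than $x$ to $\mathcal Q^x$ cannot decrease the number, or the remaining work, of the jobs of size at most $x$.

### 3.2. The jobs in the system are conditionally Poisson

We use the Mecke formula [10, Chapter 4]. It says that for $f\ge0$,
$$E\sum_{\substack{z_1,\dots,z_j\in\omega\\ \text{distinct}}}f\big(z_1,\dots,z_j,\omega\setminus\{z_1,\dots,z_j\}\big)=\int E f(z_1,\dots,z_j,\omega)\,d\mu^j.$$
Since $S$ has a density, ties between remaining sizes occur only on null sets, which we ignore.

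**Lemma 4.** *Fix $x$ and $t$. Let $\eta$ be the set of jobs that $\mathcal Q^x$ has completed by time $t$, and let $\zeta$ be the set present at time $t$. There is a set $R=R(\eta)\subset(-\infty,t]\times(0,x]$ with the following properties.*

1. *Given $\eta$, the set $\zeta$ is a Poisson process with intensity $\mu$ restricted to $R$. In particular, $N^x(t)$ is conditionally Poisson with mean $\Lambda=\mu(R)$.*
2. *If a job of size at most $x$ would be present at time $t$ after being added to the input of $\mathcal Q^x$, then it lies in $R$. In particular, $R\supset R_0=\{(t',y):0\le t-t'<y\le x\}$, so that $\Lambda\ge\mu(R_0)=k-v(x)$.*

*Proof.* Take $t=0$. In this proof, $\omega$ denotes the input of $\mathcal Q^x$ up to time $0$.

Call a set of jobs $\eta$ *closed* if SRPT, run on $\eta$ alone, completes all of it by time $0$. In that run, let $\tau(t_1,t_2)$ be the amount of time in $[t_1,t_2]$ with fewer than $k$ jobs present. Let $\xi(t_2)$ be the largest remaining size at time $t_2$, or zero if no job is present. Define
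$$R(\eta)=\big\{(t_1,y)\in(-\infty,0]\times(0,x]:\ y-\tau(t_1,t_2)>\xi(t_2)\text{ for all }t_2\in[t_1,0]\big\}.$$

We claim the following for disjoint $\eta$ and $\zeta$, with $\zeta$ finite. SRPT on $\eta\cup\zeta$ completes exactly the jobs of $\eta$ by time $0$ if and only if $\eta$ is closed and $\zeta\subset R(\eta)$.

Consider the auxiliary schedule that runs SRPT on $\eta$, and runs SRPT on $\zeta$ with the servers left over. The least remaining size in $\zeta$ decreases exactly when fewer than $k$ jobs of $\eta$ are present. Until it first reaches zero, its value at time $t_2$ is therefore
$$\min\{y-\tau(t_1,t_2):(t_1,y)\in\zeta,\ t_1\le t_2\}.$$
So "$\eta$ is closed and $\zeta\subset R(\eta)$" holds exactly when the auxiliary schedule has two properties:

- it completes exactly the jobs of $\eta$ by time $0$;
- each job of $\eta$ is always smaller than each job of $\zeta$ present with it.

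If these properties hold, the auxiliary schedule is SRPT. Conversely, SRPT never changes the order of two jobs that are both present. So if SRPT completes exactly $\eta$, it has both properties and coincides with the auxiliary schedule. This proves the claim.

By the claim and the Mecke formula, for $f\ge0$,
$$E[f(\eta,\zeta);|\zeta|=j]=\frac1{j!}\,E\Big[\mathbf 1\{\omega\text{ closed}\}\int_{R(\omega)^j}f(\omega,\{z_1,\dots,z_j\})\,d\mu^j\Big].$$
Taking $f=1$ and summing over $j$ shows that $\Lambda$ is a.s. finite. The formula then identifies the conditional law of $\zeta$ as the one in part 1.

For part 2, suppose an added job $z$ is present at time $0$. Let $\eta'$ and $\zeta'$ be the completed and present jobs for the input $\omega\cup\{z\}$. Then $z\in\zeta'\subset R(\eta')$. The claim, applied to $\eta'$ and $\zeta'\setminus\{z\}$, shows that $\eta'=\eta$. ∎

Write $N=N^x(t)$. For integers $j\ge0$ and functions $f\ge0$, part 1 gives
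$$(j+1)P(N\le j+1)\ge E[N;N\le j+1]=E[\Lambda;N\le j],\tag{4}$$
$$E\Big[\sum_{z\in\zeta}f(z);\,N\le j\Big]\le E\Big[\int_Rf\,d\mu;\,N\le j\Big].\tag{5}$$

## 4. Upper bound in terms of idle servers

Consider the full stationary system at time $0$. Let $X_1\le\dots\le X_N$ be the remaining sizes, and set $X_j=\infty$ for $j>N$. Let $K=N\wedge k$ be the number of jobs in service. Define
$$I_r=\#\{j\le k:X_j>r\},\qquad\Gamma(r)=\frac1r\int_0^rE[I_yI_r]\,dy.$$
Thus $I_r$ counts the servers that are not working on a job of remaining size at most $r$. It is nonincreasing in $r$, and $I_r\le I^r(0)$ by (M).

**Proposition 1.**

(a) $\displaystyle\operatorname{Var}(K)+2E\sum_{k<j\le N}u(X_j)=a.$

(b) *For every $s>0$,*
$$E\sum_{j\le N}\Big(1\wedge\frac{X_j}s\Big)\le n_*+\frac{\Gamma(s)}{v(s)}+\int_s^\infty\Gamma(r)\,d\frac1{v(r)}.$$

*Proof.* We use three test functions. Each is absolutely continuous in time between arrivals. Its value, its derivative and its jumps are bounded by a multiple of $1+N^2$. In stationarity, its mean rate of decrease through service therefore equals its mean rate of increase through arrivals.

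For bounded $f$, the test function $\sum_{j\le N}\int_0^{X_j}f$ gives
$$E\sum_{j\le K}f(X_j)=\int_0^\infty f(x)\,\nu(x,\infty)\,dx.\tag{6}$$
In particular, $E[K]=a$ and $E[I_r]=u(r)$. Applied to $\mathcal Q^x$, it gives $E[I^x(t)]=v(x)$.

For (a), use $\sum_{i,j\le N}X_i\wedge X_j$. Service decreases it at rate
$$N^2-(N-K)^2=K^2+2k(N-K).$$
Arrivals increase it at mean rate $a+2\sum_{j\le N}(k-u(X_j))$. By (6), $E\sum_{j\le K}(k-u(X_j))=a^2/2$. Equating the two mean rates proves (a).

For (b), let $\psi(x)=\int_x^\infty dr/(r^2v(r))$ and $\phi(x)=x\,\psi(x\vee s)$. Use
$$\sum_{i<j\le N}X_i\phi(X_j)+\frac12\sum_{j\le N}X_j\phi(X_j).$$
An arrival of size $y$ adds $\sum_{j\le N}X_j\,y\,\psi(X_j\vee y\vee s)+\frac12y\phi(y)$. By Fubini's theorem,
$$\int y\,\psi(y\vee z)\,\nu(dy)=k\psi(z)-1/z.$$
By (6), the mean service drift of the second sum cancels the arrival term $\frac12\int y\phi(y)\,\nu(dy)$. What remains is
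$$E\sum_{j\le N}\Big(k\phi(X_j)-\Big(1\wedge\frac{X_j}s\Big)\Big)=E\sum_{j\le N}\big((j-1)\wedge k\big)\phi(X_j)+E\sum_{i<j\le K}X_i\phi'(X_j).$$
With the convention $\phi'(\infty)=0$, this rearranges to
$$E\sum_{j\le N}\Big(1\wedge\frac{X_j}s\Big)=E\sum_{j\le K}\phi(X_j)+E\sum_{i\le K}\ \sum_{i<j\le k}\big[\phi(X_i)-X_i\phi'(X_j)\big].$$

By (6) and (2), the first term is at most $\int x\psi(x)\,\nu(x,\infty)\,dx=n_*$.

The bracket vanishes when $X_j<s$. For $X_j>s$, put $c_i(r)=1\wedge(X_i/r)$. The bracket then equals
$$\int_s^{X_j}\frac{-c_i'(r)}{v(r)}\,dr+\frac{c_i(X_j)}{v(X_j)}=\frac{c_i(s)}{v(s)}+\int_s^{X_j}c_i(r)\,d\frac1{v(r)}.$$
This also holds for $X_j=\infty$, with $c_i(\infty)=0$. To finish, extend the sum to all $i,j\le k$, and use
$$\sum_{j\le k}\mathbf 1\{X_j>r\}=I_r,\qquad\sum_{i\le k}c_i(r)=\frac1r\int_0^rI_y\,dy.\qquad∎$$

## 5. Bounds on the number of idle servers

In this section we bound $E[I_yI_r]$. We first need some notation for scales.

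For $0<\ell\le L(\infty)$, let $y_\ell$ be the least $y$ with $L(y)=\ell$. The letter $J$ always denotes a power of two with $1\le J\le L(\infty)$. Define
$$B_J=\frac2J\int_{y_{J/2}}^{y_J}\beta\,dL\ge1,\qquad D_J=\sqrt{k/J}\;B_J^{1/4}+B_J.$$
Lemma 3 gives $\sum_JJB_J\le4n_*$ and $J\le2n_*$. Therefore
$$\sum_JJD_J=\sum_J\Big(\sqrt k\,J^{1/4}(JB_J)^{1/4}+JB_J\Big)\lesssim\sqrt{kn_*}+n_*.\tag{7}$$

**Proposition 2.** *Let $0<y\le r$, and write $\hat v=v\wedge\sqrt k=\sqrt k\,e^{-L}$.*

(a) *In all cases,*
$$E[I_yI_r]\lesssim u(r)v(y)+\sqrt k\,\big[u(r)(L(r)-L(y))+\hat v(r)\big].$$

(b) *If $J\le L(y)\le L(r)\le4J$, then*
$$E[I_yI_r]\lesssim D_J\big[u(r)(L(r)-L(y))+v(r)\big].$$

By (4), such bounds follow from lower bounds on the mean of $\Lambda$ given that few jobs are present. We obtain these in Sections 5.1 and 5.2.

### 5.1. Preliminary conditional estimates

Call an event $A$ *decreasing* if deleting a point from a configuration in $A$ leaves it in $A$. By Lemma 1, $\{N^x(0)\le j\}$ is decreasing.

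In this subsection, $A$ is decreasing and $P(A)\ge e^{-H}$, where $H\ge1$. We write $P_A$ and $E_A$ for probability and expectation given $A$, and put
$$d=d(H)=\max\Big\{1,\tfrac1{36}\sqrt{k/H}\Big\}.$$
The first lemma says that, even given $A$, idle servers come in groups of about $d$ or more.

**Lemma 5.** *For all $x$ and $t$,*
$$P_A(I^x(t)>0)\le\frac{E_A[I^x(t)]}{d}+e^{-H}.$$

*Proof.* We may assume $d>1$. Let $b=3\sqrt{kH}$ and $q=\lfloor3d\rfloor$. Then $b\le k$, $qb\le k/4$ and $q^2\le k/144$.

Condition on the set $\eta$ of Lemma 4, and on the points of $\omega$ outside $(-\infty,t]\times(0,x]$. Let $p_j$ be the conditional probability of $A\cap\{N^x(t)=j\}$. It equals $e^{-\Lambda}/j!$ times the integral of $\mathbf 1_A$ over $R^j$. Since $A$ is decreasing, $p_j\le(\Lambda/j)\,p_{j-1}$.

Suppose $\Lambda\le k+b$. For $k-q\le j<k$,
$$p_{j-q}\ge\Big(\frac{k-2q}{k+b}\Big)^qp_j\ge\Big(1-\frac{q(b+2q)}k\Big)p_j\ge\frac{p_j}2.$$
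Consequently
$$\sum_{j<k}p_j\le3\sum_{j<k-q}p_j\le\frac3{q+1}\sum_{j<k}(k-j)p_j\le\frac1d\sum_{j<k}(k-j)p_j.$$

If instead $\Lambda>k+b$, the Chernoff bound for the Poisson distribution gives
$$\sum_{j<k}p_j\le e^{-b^2/(2(k+b))}\le e^{-2H}.$$
Take expectations and divide by $P(A)$. ∎

The second lemma bounds the unused capacity. One function $h$ serves for all sizes and all time windows.

**Lemma 6.** *There is a function $h\ge0$ with $\int_0^\infty h^2\le2H$ such that, for all $x,t>0$,*
$$E_A\int_{-t}^0I^x(t')\,dt'\le v(x)\,t+\sigma(x)\int_0^th+E_A[W^x(0)].$$

*Proof.* By the Mecke formula, $\omega$ has intensity $(1-g)\mu$ under $P_A$, where
$$g(z)=1-\frac{P(\omega\cup\{z\}\in A)}{P(A)}\in[0,1].$$
Let $f$ be the restriction of $g$ to a set of finite measure. Jensen's inequality and the Laplace functional of $\omega$ give
$$e^{-\int f(1-g)\,d\mu}\le E_A\,e^{-\sum_{z\in\omega}f(z)}\le e^{H-\int(1-e^{-f})\,d\mu}\le e^{H-\int f\,d\mu+\frac12\int f^2\,d\mu}.$$
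Hence $\int f^2\,d\mu\le2H$, and so $\int g^2\,d\mu\le2H$.

Put $h(t)^2=\int g(-t,y)^2\,\nu(dy)$. By the Cauchy–Schwarz inequality, the work arriving to $\mathcal Q^x$ during $(-t,0]$ has conditional mean at least $(k-v(x))t-\sigma(x)\int_0^th$. The integral of $I^x$ over this interval equals $kt$, minus that work, plus $W^x(0)-W^x(-t)$. ∎

### 5.2. Progress of an artificial job

We insert artificial jobs only at sizes where $v$ does not fall abruptly. The next lemma, proved in the Appendix, provides enough such sizes.

**Lemma 7.** *There is an absolute constant $J_0$ with the following property. If $J\ge J_0$ and $B_J\le e^{J/20}$, then there is a set $G\subset(y_{J/2},y_J]$, with $p:=\int_GdL\ge1$, such that*
$$v(y/2)\le e^2v(y)\ \text{ for }y\in G,\qquad p\gtrsim JB_J^{-1/4},\qquad\int_G\beta\,dL\lesssim\frac{p^3B_J}{J^2}.$$

**Lemma 8.** *After increasing $J_0$ if necessary, the following holds. Let $J\ge J_0$, $B_J\le e^{J/20}$ and $L(x)\ge J$. Suppose $A=\{N^x(0)\le j\}$ has probability at least $e^{-10J}$. Then the variable $\Lambda$ of Lemma 4, for $\mathcal Q^x$ at time $0$, satisfies*
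$$E_A[\Lambda]-k\gtrsim k/D_J.$$

*Proof.* Let $H=10J$, $d=d(H)$ and $B=B_J$. Note that $d\gtrsim\sqrt{k/J}$. Take $G$ and $p$ from Lemma 7, and put
$$b=\int_G\beta\,dL,\qquad v_0=v(y_{J/2})=\sqrt k\,e^{-J/2},\qquad\delta=\frac1{400}\min\Big\{d,\frac{d^2p^2}{Hb}\Big\}.$$
By Lemma 7,
$$\delta p\gtrsim J\min\{dB^{-1/4},\,d^2/B\}\gtrsim k/D_J.\tag{8}$$
The middle expression is at least $Jd/B\gtrsim\sqrt{kJ}\,e^{-J/20}$. Also, $b\le Je^{J/20}$ and $p\ge1$. So, for $J_0$ large enough,
$$v_0\le\delta p/8,\qquad v_0b\le dp/20.\tag{9}$$

Let
$$\Delta=E_A[\mu(R\setminus R_0)]=E_A[\Lambda]-k+v(x).$$
Since $v(x)\le v_0$, it suffices by (8) and (9) to prove that $\Delta\ge\delta p/4$. Suppose for contradiction that $\Delta<\delta p/4$.

*The artificial job.* For $y\in G$, define
$$t(y)=\frac{\delta y}{v(y)},\qquad F(y)=\int_{-t(y)}^0\mathbf 1\{I^{y/2}(t')>0\}\,dt'.$$
Add to $\mathcal Q^x$ a job of size $y$ that arrives in $[-t(y),0]$. While its remaining size exceeds $y/2$, every job of size at most $y/2$ has priority over it. By (M), it is then served only at times when $I^{y/2}>0$. So if $F(y)<y/2$, the job is present at time $0$, and it lies in $R$ by Lemma 4.

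On $G$ we have $t(y)\,\nu(dy)=\delta\,dL(y)$. Also, $\int_Gy\,\nu(dy)\le v_0$. Markov's inequality now gives
$$\Delta\ge\int_G\big(t(y)\,P_A(F(y)<y/2)-y\big)\,\nu(dy)\ge\delta\int_G\Big(1-\frac{2E_A[F(y)]}y\Big)dL(y)-v_0.\tag{10}$$

Put $\kappa(t)=t^{-1/2}\int_0^th$, with $h$ from Lemma 6. We apply Lemmas 5 and 6 to $\mathcal Q^{y/2}$, using $v(y/2)\le e^2v(y)$ and $\sigma(y/2)^2\le yv(y)\beta(y)$. This gives
$$\frac{E_A[F(y)]}y\le\Big(\frac{e^2\delta}d+\frac{e^{-H}\delta}{v(y)}\Big)+\frac{\sqrt{\delta\beta(y)}}d\,\kappa(t(y))+\frac{E_A[W^{y/2}(0)]}{d\,y}.\tag{11}$$
We integrate the three terms over $G$ with respect to $dL$.

*First term.* On $G$ we have $v(y)\ge\sqrt k\,e^{-J}\ge d\,e^{-H}$. The term is thus at most $9\delta/d$, and its integral is at most $9p/400$.

*Second term.* Hardy's inequality [8] gives
$$\int_0^\infty\kappa(t)^2\,\frac{dt}t=\int_0^\infty\Big(\frac1t\int_0^th\Big)^2dt\le4\int_0^\infty h^2\le8H.$$
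The function $t(y)$ is increasing, and $d\log t(y)\ge dL(y)$. Hence $\int_G\kappa(t(y))^2\,dL(y)\le8H$. By the Cauchy–Schwarz inequality, the integral of the second term is at most $\sqrt{8\delta bH}/d\le0.15\,p$.

*Third term.* By (M), $W^{y/2}(0)$ is at most the sum of the original sizes of those jobs in $\zeta$ whose size is at most $y/2$. Apply (5), and split $R$ into $R_0$ and its complement:
$$E_A[W^{y/2}(0)]\le\sigma(y/2)^2+E_A\int_{R\setminus R_0}y'\,\mathbf 1\{y'\le y/2\}\,\mu(dt',dy').$$
For $y\in G$ we have $L(y)-L(y/2)\le2$. So $G$ has $dL$-measure at most $2$ in every interval $[z,2z]$. Summing over dyadic intervals gives
$$\int_{G\cap[2y',\infty)}\frac{y'}y\,dL(y)\le2\qquad\text{for every }y'>0.$$
Also, $\sigma(y/2)^2/y\le v_0\beta(y)$ on $G$. By (9) and our assumption on $\Delta$, the integral of the third term is at most
$$\frac{v_0b+2\Delta}d\le\frac p{20}+\frac p{800}.$$

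The three bounds sum to less than $p/4$. Then (10) and (9) give $\Delta\ge\delta p/2-v_0>\delta p/4$, a contradiction. ∎

### 5.3. Proof of Proposition 2

Write $I=I^y(0)$, $P_i=P(I\ge i)$ and $T(z)=E[(I-z)^+]$. Then $T(0)=v(y)$, and $T(z)=\sum_{i>z}P_i$ for integers $z\ge0$.

Recall that $I_r\le I_y\le I$ and $E[I_r]=u(r)$. For every $z\ge0$, it follows that
$$E[I_yI_r]\le z\,u(r)+E[I(I-z)^+],\qquad E[I(I-z)^+]=zT(z)+2\int_z^\infty T.\tag{12}$$
For $1\le i<k$, inequality (4) with $j=k-i-1$ gives
$$(k-i)P_i\ge E[\Lambda;\,I\ge i+1].\tag{13}$$

(a) Since $\Lambda\ge k-v(y)$, inequality (13) implies
$$P_{i+1}\le(1-k^{-1/2})P_i\qquad\text{for }i\ge v(y)+\sqrt k.\tag{14}$$
Summing over $i$ shows that $T$ contracts by the same factor at each integer step beyond $v(y)+\sqrt k$. Hence $T(z)\lesssim v(y)\,e^{(v(y)-z)/\sqrt k}$ for all $z\ge0$, and so
$$E[I(I-z)^+]\lesssim\sqrt k\,v(y)\exp\Big(\frac{v(y)}{\sqrt k}-\frac z{2\sqrt k}\Big).$$
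Take $z=4v(y)+2\sqrt k\,(L(r)-L(y))$. Since $ve^{-v/\sqrt k}\le\hat v$, the right side is at most $\sqrt k\,\hat v(r)$. Substituting in (12) proves (a).

(b) Here $v(y)\le\sqrt k$. If $J<J_0$ or $B_J>e^{J/20}$, then $D_J\gtrsim\sqrt k$, and (b) follows from (a).

Otherwise, Lemma 8 and (13) give a number $D$ with $1\le D\lesssim D_J$ such that
$$P_{i+1}\le(1-1/D)P_i\qquad\text{whenever }i\ge1\text{ and }P_{i+1}\ge e^{-10J}.$$
Let $z$ be an integer. The terms of $\sum_{i>z}P_i$ that are at least $e^{-10J}$ then contribute at most $v(y)(1-1/D)^z$. Every other term is at most $e^{-5J}P_i^{1/2}$, and $P_i\lesssim e^{-i/\sqrt k}$ by (14). Thus, for all real $z\ge0$,
$$T(z)\lesssim v(y)\,e^{-z/D}+\sqrt k\,e^{-5J}e^{-z/(2\sqrt k)}.$$
It follows that
$$E[I(I-z)^+]\lesssim D\,v(y)\,e^{-z/(2D)}+k\,e^{-5J}.$$
Take $z=2D(L(r)-L(y))$, so that the first term equals $Dv(r)$. Since $L(r)\le4J$, the second term is at most $\sqrt k\,e^{-J}v(r)\le D_Jv(r)$. Substituting in (12) proves (b). ∎

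## 6. Proofs of Theorems 1 and 2

Write $Q=n_{\rm SRPT}-a=E[(N-k)^+]$. We will use the elementary bound
$$\int_{y_0}^r(L(r)-L(y))\,dy\le\int_{y_0}^ry\,dL(y)\qquad(0\le y_0\le r).\tag{15}$$

*Proof of Theorem 2.* Since $u\ge k-a$, Proposition 1(a) gives $2(k-a)Q\le a$. This is the first bound.

For the second, let $s\downarrow0$ in Proposition 1(b). As $\Gamma\le k^2$, this gives
$$n_{\rm SRPT}\le n_*+k+\int_0^\infty\Gamma\,d(1/v).$$
By Proposition 2(a) and (15),
$$\Gamma(r)\lesssim\frac{u(r)}r\int_0^rv(y)\,dy+\sqrt k\,\frac{u(r)}r\int_0^ry\,dL(y)+\sqrt k\,\hat v(r).$$
Integrate against $d(1/v)$, using Fubini's theorem and (3) for the first two terms. The three integrals are at most $a$, $\sqrt k\,L(\infty)$ and $\sqrt k\,(1+L(\infty))$. Finally, $L(\infty)\le\log\frac1{1-\rho}$. ∎

*Proof of Theorem 1.* If $\rho\le1/2$, then $Q\le\rho\le n_*$ by Theorem 2 and Lemma 3. Assume $\rho>1/2$. Then $n_*\ge1/2$ and $k\le2a$, so it suffices to show that $Q\lesssim\sqrt{kn_*}+n_*$.

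Let $\theta=\sqrt{k/(4n_*)}$, which is less than $k$. If $\theta\le k-a$, Theorem 2 gives $Q\le k/(2\theta)=\sqrt{kn_*}$. Otherwise, choose $s>0$ with $u(s)=\theta$.

By Proposition 1(a), the mean number of waiting jobs of remaining size at most $s$ is at most $k/(2\theta)$. Proposition 1(b) bounds the mean number of jobs of remaining size greater than $s$. Hence
$$Q\le\sqrt{kn_*}+n_*+\frac{\Gamma(s)}{v(s)}+\int_s^\infty\Gamma(r)\,d\frac1{v(r)}.\tag{16}$$

*The boundary term.* We have $L(s)-L(y)\le\log(v(y)/v(s))$ for $y\le s$. By Proposition 2(a), Jensen's inequality and Lemma 3,
$$\frac{\Gamma(s)}{v(s)}\lesssim\theta\beta(s)+\sqrt k\,(1+\log\beta(s))\lesssim\sqrt{kn_*}.$$

*The integral.* If $L(r)<2$, Proposition 2(a) gives
$$\Gamma(r)\lesssim u(r)v(r)\beta(r)+\sqrt k\,\hat v(r).$$
If $L(r)\ge2$, choose $J$ with $2J\le L(r)<4J$. Use Proposition 2(a) for $y<y_J$, and Proposition 2(b) with (15) for $y\ge y_J$. This gives
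$$\Gamma(r)\lesssim u(r)v(r)\beta(r)+\sqrt k\,\frac{y_J}r\,(1+L(r))\,v(r)+D_J\Big[v(r)+\frac{u(r)}r\int_{y_J}^ry\,dL(y)\Big].$$
We integrate each of these terms against $d(1/v)$ over $r\ge s$.

First, $u(r)\le\theta$ for $r\ge s$. By Lemma 3, the term $uv\beta$ contributes at most
$$\theta\int\beta\,d(-\log v)\le2\theta n_*=\sqrt{kn_*}.$$

Second, the term $\sqrt k\,\hat v$ on $\{L<2\}$ contributes at most $3\sqrt k\lesssim\sqrt{kn_*}$.

Third, $V(r)\ge y_Jv(y_J)$ implies $y_J/r\le\beta(r)\,e^{-L(r)/2}$. Since also $y_J/r\le1$, we get $y_J/r\le\sqrt{\beta(r)}\,e^{-L(r)/4}$. By the Cauchy–Schwarz inequality and Lemma 3, the term containing $y_J/r$ contributes at most
$$\sqrt k\int(1+L)\,e^{-L/4}\sqrt\beta\,dL\lesssim\sqrt{kn_*}.$$

Fourth, fix $J$ and integrate the term containing $D_J$ over $\{2J\le L(r)<4J\}$. By Fubini's theorem and (3), the result is at most $D_J(2J+3J)$. By (7), the sum over $J$ is $\lesssim\sqrt{kn_*}+n_*$.

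Inserting these estimates in (16) proves the first assertion. The second follows from (1). ∎

## 7. Lower bound and proof of Theorem 3

We first show that, for every size distribution,
$$\big((n_{\rm SRPT}-k)^+\big)^2\ge k\log\frac1{(ek)^{3/2}(1-\rho)}.\tag{17}$$
By Lemma 2, we may assume that $S\le M$ has a density.

Let $Z_m$ be Poisson with mean $m$, and put $\chi(m)=E[(k-Z_m)^+]$. This function is decreasing. It is also convex, since $\chi''(m)=P(Z_m=k-1)$. Apply Lemma 4 with $x=M$, so that $E[\Lambda]=n_{\rm SRPT}$. With $z=(n_{\rm SRPT}-k)^+$, Jensen's inequality gives
$$k(1-\rho)=E[\chi(\Lambda)]\ge\chi(k+z)\ge P(Z_{k+z}=k-1)=\frac{e^{-k}k^k}{k!}\,e^{-z}\Big(1+\frac zk\Big)^{k-1}.$$
Now use $k!\le e\sqrt k\,(k/e)^k$, together with
$$e^{-z}(1+z/k)^{k-1}\ge e^{-z^2/(2k)-z/k}\ge e^{-z^2/k-1/2}.$$
The right side above is therefore at least $e^{-3/2}k^{-1/2}e^{-z^2/k}$, which proves (17).

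When $1-\rho\le(ek)^{-3}$, inequality (17) gives the first assertion of Theorem 3.

Now let $S$ be Pareto with $1<\alpha<2$. The part of (2) over $r\le1$ is $\lambda/(2k)\le1/2$. For $r\ge1$ we have $w(r)\le\lambda r^{2-\alpha}/(2-\alpha)$ and $-v'(r)=\lambda\alpha r^{-\alpha}$. Hence
$$n_*\le\frac12+\frac1{\alpha(2-\alpha)}\log\frac1{1-\rho}.$$
The first assertion then gives $n_{\rm SRPT}-a\ge c'_\alpha\sqrt{kn_*}$ for some $c'_\alpha>0$. This suffices when $n_*\le2k$. When $n_*>2k$, inequality (1) gives $n_{\rm SRPT}-a\ge n_*/2$, which suffices as well. ∎

## 8. Conclusion

Under Poisson arrivals, the mean response time of multiserver SRPT is within an absolute constant factor of optimal. The logarithmic loss of the adversarial model therefore does not occur in the M/G/k queue. Our bound on the mean number of waiting jobs is sharp up to a constant.

The constant produced by the proof is large, and we have not tried to optimize it. Determining the supremum of $n_{\rm SRPT}/n_{\rm OPT}$ remains open. It would also be of interest to prove a constant-factor guarantee for the Gittins policy with unknown job sizes. Lemma 4 uses the fact that SRPT never reverses the order of two jobs, so that extension needs a new idea. The same is true of non-Poisson arrivals.

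## Appendix

### A.1. Proof of Lemma 1

Let $x_i(t)$ and $x_i'(t)$ be the $i$th largest remaining sizes in systems 1 and 2. Let $N_1$ and $N_2$ be their numbers of jobs.

The inequalities $x_i\le x_i'$ for all $i$ say that, for every $r\ge0$, system 1 has no more jobs exceeding $r$ than system 2. Arrivals preserve this property.

Between arrivals, $x_i$ decreases at unit rate if $N_1-k_1<i\le N_1$, and is constant otherwise. The same holds for $x_i'$, with $N_2$ and $k_2$. The paths are piecewise linear. A first violation would therefore start at a time when all the inequalities hold, $x_i=x_i'>0$ for some $i$, and $x_i'$ is decreasing while $x_i$ is not. But at such a time $i\le N_1$ and $i>N_2-k_2\ge N_1-k_1$. So $x_i$ is decreasing too, a contradiction. ∎

### A.2. Proof of Lemma 2

Let $\nu_M$ be the restriction of $\nu$ to $(0,M]$. By Lemma 1, the mean number of jobs at time $t$, from an empty start, is nondecreasing in both $t$ and $M$. For fixed $t$, the truncated and original systems agree on $[0,t]$ once $M$ is large. Therefore
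$$n_{\rm SRPT}(\nu)=\sup_Mn_{\rm SRPT}(\nu_M).$$

Let $\nu_{M,\varepsilon}^\pm$ be obtained from $\nu_M$ by multiplying each size by an independent copy of $1\pm\varepsilon U$, where $U$ is uniform on $(0,1)$. For small $\varepsilon$, these measures have densities, bounded support and load below one. By Lemma 1,
$$n_{\rm SRPT}(\nu^-_{M,\varepsilon})\le n_{\rm SRPT}(\nu_M)\le n_{\rm SRPT}(\nu^+_{M,\varepsilon}).$$

As $\varepsilon\downarrow0$, the values of $a$ for these measures converge to the value for $\nu_M$. So do the values of $n_*$, by (2) and dominated convergence. Both quantities are no larger for $\nu_M$ than for $\nu$, and $a(\nu_M)\to a$ as $M\to\infty$.

The upper bounds in Theorems 1 and 2 are continuous and nondecreasing in $(a,n_*)$, so they pass to the limit along $\nu^+_{M,\varepsilon}$. Inequality (17) passes to the limit along $\nu^-_{M,\varepsilon}$. ∎

### A.3. Proof of Lemma 7

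Write $B=B_J$ and $\beta_\ell=\beta(y_\ell)$. The function $V$ is increasing, and $V(y)/y$ is nonincreasing. So, for $y\le y'$ with $L(y)>0$,
$$\frac y{y'}\,e^{L(y')-L(y)}\beta(y)\le\beta(y')\le e^{L(y')-L(y)}\beta(y).\tag{18}$$
The upper bound gives
$$\int_{y_\ell}^{y_{\ell+1}}\beta\,dL\le e\beta_\ell,\qquad\sum_{J/2<\ell\le J}\beta_\ell\le\frac{eJB}2.\tag{19}$$

Call an integer $\ell$ with $J/2<\ell<J$ *good* if $y_\ell\ge2y_{\ell-1}$. If $\ell$ is good and $y\in(y_\ell,y_{\ell+1}]$, then $y/2\ge y_{\ell-1}$, and so $v(y/2)\le e^2v(y)$. If $\ell$ is not good, the lower bound in (18) gives $\beta_\ell\ge\gamma\beta_{\ell-1}$, where $\gamma=e/2>1$.

Divide these integers into an initial stretch containing no good integer, followed by *runs*. A run consists of a good integer and all the integers after it, up to but not including the next good one.

If the initial stretch has length $m_0$, then $\gamma^{m_0}\le eJB/2$ by (19). Since $B\le e^{J/20}$ and $\log\gamma>0.3$, we have $m_0\le J/4-1$ for $J\ge J_0$. The runs therefore have total length at least $J/4$.

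Let $m_1\ge m_2\ge\cdots$ be the lengths of the runs. There are at most $J$ of them, and
$$\sum_{i\le J}\tfrac18\sqrt{J/i}<J/4.$$
So there is an index $p\ge1$ for which $q:=m_p\ge\frac18\sqrt{J/p}$. In other words, $J/p\le64q^2$.

Let $G$ be the union of the intervals $(y_\ell,y_{\ell+1}]$, where $\ell$ ranges over the first elements of the $p$ longest runs. Then $\int_GdL=p$, and $v(y/2)\le e^2v(y)$ on $G$.

If one of these runs starts at $\ell$ and ends at $\ell'$, then $\beta_\ell\le\gamma^{1-q}\beta_{\ell'}$. By (19),
$$p\le\int_G\beta\,dL\lesssim\gamma^{-q}JB.$$
It follows that $\gamma^q\lesssim q^2B$. Hence $q^8\lesssim B$, and $J/p\lesssim B^{1/4}$. Finally,
$$(J/p)^3\int_G\beta\,dL\lesssim q^6\gamma^{-q}JB\lesssim JB,$$
which is the last assertion. ∎
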